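\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\def\Z#1{{\bf Z}(#1)}
\def\cent#1#2{{\bf C}_{#1}(#2)}
\def\norm#1#2{{\bf N}_{#1}(#2)}
\def\Aut{{\rm Aut}}
\def\Cay{{\rm Cay}}
\def\Dic{{\rm Dic}}
\def\Sym{{\rm Sym}}
\def\Alt{{\rm Alt}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title[Cayley graphs with extra automorphisms]{The optimal bound on the proportion of Cayley graphs with extra automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a group of order $n$ and let $B$ be the group of permutations that are automorphisms of every Cayley graph on $R$. For generalised dicyclic $R$, Morris, Spiga and Verret proved that the proportion of Cayley graphs on $R$ with automorphism group larger than $B$ is at most $2^{-n/512+o(n)}$. For arbitrary groups, Xia and Zheng later obtained a subexponential bound. We give an elementary proof that this proportion is $O(2^{-n/32})$ for every group. This is optimal up to the implied constant, even among generalised dicyclic groups, where we determine the extremal family. Using the classification of finite simple groups, we also show that a random Cayley graph on $R$ has automorphism group $B$ with high probability as soon as the expected valencies of the graph and its complement exceed a constant multiple of $(\log n)^5$.
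\end{abstract}
\maketitle

\section{Introduction}

Groups and graphs are finite throughout, loops are permitted, and $\log$ is the logarithm to base $2$. Given an inverse-closed subset $S$ of a group $R$, the \emph{Cayley graph} $\Cay(R,S)$ has the elements of $R$ as vertices, with $u$ adjacent to $v$ when $uv^{-1}\in S$. We identify $R$ with its right regular representation, so that $R\leq\Aut(\Cay(R,S))$. When equality holds, the graph is a \emph{graphical regular representation}, or \emph{GRR}.

By a theorem of Godsil~\cite{Godsil}, a sufficiently large group has a GRR unless it is abelian of exponent greater than $2$ or is of the following kind.

\begin{definition}
Suppose that $A$ is an abelian group of exponent greater than $2$ containing an involution $y$. We write $\Dic(A,y,x)$ for the group of order $2|A|$ obtained by adjoining to $A$ an element $x$ that inverts $A$ and satisfies $x^2=y$. Such groups are called \emph{generalised dicyclic}.
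\end{definition}

Both exceptions are explained by the group
\[
B=\bigcap_{S=S^{-1}}\Aut(\Cay(R,S)),
\]
which is known explicitly (see~\cite{BDS} or~\cite[Theorem~3.2]{AM}). If $R$ is abelian of exponent greater than $2$, then $B=R\rtimes\langle\iota\rangle$ with $\iota$ the inversion map. If $R=\Dic(A,y,x)$, then $B$ contains the map $\iota$ that is the identity on $A$ and inversion on $R\setminus A$. Here again $B=R\rtimes\langle\iota\rangle$, unless $R\cong\Q_8\times\C_2^\ell$, when $B$ is the group of~\cite[Notation~4.1]{MSV} and $|B:R|=8$. For all other groups, $B=R$. In particular, $|B:R|\leq 8$ in every case.

Let $\varepsilon(R)$ be the proportion of inverse-closed subsets $S$ of $R$ for which $\Aut(\Cay(R,S))\neq B$. Our starting point is the following result of Morris, Spiga and Verret.

\begin{theorem}[{\cite[Theorems~1.4--1.6]{MSV}}]\label{th:MSV}
Let $R$ be generalised dicyclic of order $n$. Then $\varepsilon(R)\leq 2^{-n/512+(\log n)^2+2}$ if $R\cong\Q_8\times\C_2^\ell$, and $\varepsilon(R)\leq 2^{-n/48+2(\log n)^2+4}$ otherwise.
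\end{theorem}

For abelian groups, Dobson, Spiga and Verret~\cite{DSV} had proved that $\varepsilon(R)\leq 2^{-n/24+o(n)}$. For the remaining groups, the assertion that $\varepsilon(R)\to0$ was a conjecture of Babai, Godsil, Imrich and Lov\'asz~\cite[Conjecture~2.1]{BaGo}. Morris and Spiga~\cite{MS} settled its analogue for digraphs, and Xia and Zheng~\cite{XZ} then settled the conjecture itself, showing that
\[
\varepsilon(R)\leq 2^{-n^{0.499}/(8(\log n)^3)+(\log n)^2+3}
\]
for large $n$. Both proofs rely on the classification of finite simple groups.

Our main result removes the hypothesis on $R$ from Theorem~\ref{th:MSV} and gives the optimal error term. Its proof does not use the classification.

\begin{theorem}\label{th:main}
If $n$ is sufficiently large, then every group $R$ of order $n$ satisfies $\varepsilon(R)\leq 300\cdot 2^{-n/32}$.
\end{theorem}

Only the factor $300$ can be improved. This is so for groups with $B=R$ (see the example after Lemma~\ref{twist}), and the next theorem shows that it is so for generalised dicyclic groups.

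\begin{theorem}\label{th:dic}
Let $R=\Dic(A,y,x)$ have order $n$.
\begin{enumerate}
\item If $A\cong\C_4^2\times\C_2^\ell$ and $y$ is a square in $A$, then $\varepsilon(R)=(2+o(1))2^{-n/32}$.
\item In every other case $\varepsilon(R)\leq 2^{-n/24+o(n)}$. Equality holds when $A\cong\C_{12}\times\C_2^\ell$ and $y$ is a square in $A$.
\item If $R\cong\Q_8\times\C_2^\ell$, then $\varepsilon(R)=2^{-n/16+o(n)}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:abelian}
If $R$ is abelian of order $n$, then $\varepsilon(R)\leq 2^{-n/16+o(n)}$. Equality holds when $R\cong\C_4^2\times\C_2^\ell$.
\end{theorem}

These theorems concern graphs of valency about $n/2$. To reach sparse graphs, let $S_q$ be the random subset of $R$ that contains each of the sets $\{r,r^{-1}\}$ independently with probability $q$. Complementation allows us to assume that $q\leq 1/2$.

\begin{theorem}\label{th:sparse}
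There are absolute constants $c_1,c_2>0$ with the following property. If $R$ is a group of order $n\geq2$ and $c_1(\log n)^5/n\leq q\leq 1/2$, then
\[
\Pr\bigl(\Aut(\Cay(R,S_q))\neq B\bigr)\leq e^{-c_2qn}.
\]
\end{theorem}

For certain abelian groups, a result of this kind with $(\log n)^2$ in place of $(\log n)^5$ is stated in~\cite[Theorem~7]{BP}. The probability bound in Theorem~\ref{th:sparse} is optimal up to the value of $c_2$, because $S_q$ is empty with probability at least $4^{-qn}$. We do not claim that the exponent $5$ is optimal. It cannot be lowered below $1$, since $\C_2^\ell$ needs $\log n$ generators, and we leave open whether $1$ suffices. Theorem~\ref{th:sparse} is the only one of the results above for which we use the classification.

Theorem~\ref{th:main} has two ingredients. The first is a short sampling argument, which shows that the permutation groups containing $R$ have only $2^{O(\sqrt n(\log n)^2)}$ different partitions into suborbits. The strategy of counting such partitions rather than groups also underlies the recent proof by Su and Xia~\cite{SX} that almost all vertex-transitive graphs are Cayley graphs. They count the orbital partitions of minimally transitive groups, using the classification, whereas a group properly containing $R$ is never minimally transitive. The second ingredient is that a fixed group $G>B$ acts on a proportion at most $2^{-n/32}$ of the Cayley graphs on $R$, together with a description of the cases close to equality. For groups with $B=R$, Spiga~\cite{Spiga} had obtained $2^{-n/96}$.

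Section~\ref{sec:prelim} contains the sampling argument and other preliminaries. Theorems~\ref{th:main}--\ref{th:abelian} are proved in Sections~\ref{sec:general} and~\ref{sec:special}, the latter dealing with abelian groups and $\Q_8\times\C_2^\ell$. Section~\ref{sec:sparse} deduces Theorem~\ref{th:sparse} from a statement about large overgroups of $B$, whose proof occupies Section~\ref{sec:large}. Unlabelled graphs and digraphs are treated in Section~\ref{sec:related}.

\section{Preliminaries}\label{sec:prelim}

We write $\C_k$ for the cyclic group of order $k$, and $\D_4$ and $\Q_8$ for the dihedral and quaternion groups of order $8$. Implied constants are absolute, and all asymptotic estimates are uniform over the groups of order $n$.

\subsection{Inverted elements and square roots}

Part~(1) of the first lemma is classical and goes back to G.~A.~Miller.

\begin{lemma}\label{roots}
Let $R$ be a group of order $n$, and let $\theta(r)$ be the number of square roots of $r$ in $R$.
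\begin{enumerate}
\item An automorphism of $R$ that inverts more than $3n/4$ elements inverts every element.
\item If $r\neq1$, then $\theta(r)\leq 3n/4$.
\item If $z$ is a central involution, then $\theta(z)-\theta(1)\leq n/2$.
\item If a subgroup $K$ does not contain every square of $R$, then at most $3n/4$ elements of $R$ have their square in $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $a$ be inverted. For more than $n/2$ elements $b$, both $b$ and $ab$ are inverted, and such $b$ commute with $a$. Hence $a$ is central. Therefore $R$ is abelian and the inverted elements form a subgroup, which must be $R$.

(2) Let $x^2=r$. Then $(ux)^2=r$ if and only if $xux^{-1}=u^{-1}$. If $\theta(r)>3n/4$, then $x$ inverts itself by~(1), and so $r=1$.

For the other parts we use the Frobenius--Schur formula $\theta=\sum_\chi\nu(\chi)\chi$, where $\chi$ runs over the irreducible characters and $\nu(\chi)\in\{0,\pm1\}$ (see~\cite[Chapter~4]{Isaacs}). A linear character has $\nu(\chi)=1$ if $\chi^2=1$, and $\nu(\chi)=0$ otherwise.

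(3) Summing over the characters with $\chi(z)=-\chi(1)$, we get
\[
\theta(z)-\theta(1)=\sum-2\nu(\chi)\chi(1)\leq\sum\chi(1)^2=n/2.
\]

(4) Let $j=|R:K|$, and let $m_\chi$ be the multiplicity of $\chi$ in the permutation character on the cosets of $K$. Then $\sum m_\chi\chi(1)=j$, and the number to be bounded is $|K|\sum\nu(\chi)m_\chi$. The linear characters contribute $l=|R:KR^2|\leq j/2$ to the last sum, where $R^2$ is the subgroup generated by the squares. The other characters contribute at most $(j-l)/2$. The total is at most $3j/4$.
\end{proof}

\subsection{Suborbits}

\begin{notation}\label{not1}
Let $R$ be a group of order $n$ and let $I=\{r\in R\mid r^2=1\}$. The sets $[r]=\{r,r^{-1}\}$ are the \emph{colours} of $R$. Let $R\leq G\leq\Sym(R)$, and let $G_1$ be the stabiliser of the vertex $1$. The \emph{suborbit} $\Orb(r)$ is the $G_1$-orbit of the vertex $r$. Put
\[
H=\{r\mid \Orb(r)=\{r\}\},\qquad F=\{r\mid\Orb(r)\subseteq[r]\},\qquad W=R\setminus F.
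\]
The sets $\Orb(r)\cup\Orb(r^{-1})$ are the \emph{cells} of $G$. The \emph{defect} $\delta(G)$ is the number of colours minus the number of cells.
\end{notation}

For a vertex $r$ and a permutation $g$, we write $r^g$ for the image of $r$. When $a$ and $b$ are both introduced as elements of $R$, however, $a^b$ means $b^{-1}ab$. The next lemma collects standard facts from Schur's theory of groups with a regular subgroup.

\begin{lemma}\label{basic}
Assume Notation~$\ref{not1}$.
\begin{enumerate}
\item If $u,v\in R$ and $g$ is uniformly distributed in $G$, then $u^g(v^g)^{-1}$ is uniformly distributed in $\Orb(uv^{-1})$.
\item $\Orb(r^{-1})=\Orb(r)^{-1}$ for $r\in R$, and $(ab)^g\in\Orb(a)b^g$ for $a,b\in R$ and $g\in G_1$. In particular, $\Orb(ab)\subseteq\Orb(a)\Orb(b)$.
\item $H$ is a subgroup of $R$, and $\Orb(hr)=h\Orb(r)$ for $h\in H$ and $r\in R$.
\item $G\leq\Aut(\Cay(R,S))$ if and only if $S$ is a union of suborbits. The proportion of inverse-closed sets $S$ with this property is $2^{-\delta(G)}$.
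\item $\delta(G)\geq(|W|+|W\cap I|)/4$, and $W=\emptyset$ if and only if $G\leq B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product $vg(v^g)^{-1}$, formed in $G$, lies in $G_1$ and sends the vertex $uv^{-1}$ to $u^g(v^g)^{-1}$. As $g$ runs over $G$, this product takes each value in $G_1$ exactly $n$ times. This proves~(1). Part~(2) follows on taking $(u,v)$ to be $(1,r)$ and $(ab,b)$, with $g\in G_1$. Part~(3) follows from~(2).

By~(2), the cells partition $R$ and are unions of colours. Together with~(1), this gives~(4). Finally, $W$ is the union of the cells that contain at least two colours, and it contains $(|W|+|W\cap I|)/2$ colours in all. The defect is at least half this number. By~(4), it is zero precisely when $G\leq B$.
\end{proof}

\begin{lemma}\label{coset}
Assume Notation~$\ref{not1}$.
\begin{enumerate}
\item Let $b\in F\setminus H$. Then $b^2\neq1$ and, for $h\in H$, we have $\Orb(hb)=\{hb,hb^{-1}\}$. Moreover, $hb\in F$ if and only if $h^b=h^{-1}$.
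\item Let $X\neq H$ be a right coset of $H$. If $X\subseteq F$, then $H$ is abelian and every element of $X$ inverts $H$. If $X\nsubseteq F$, then $|X\cap W|\geq|H|/4$, and $|X\cap W|\geq|H|/2$ when $H$ is abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
In~(1), the suborbit $\Orb(b)$ consists of the two distinct elements $b$ and $b^{-1}$, and Lemma~\ref{basic}(3) gives $\Orb(hb)$. Thus $hb\in F$ if and only if $hb^{-1}=b^{-1}h^{-1}$, as required.

In~(2), we may assume that $X=Hb$ with $b\in F$. Then $X\cap F=Jb$, where $J=\{h\in H\mid h^b=h^{-1}\}$. If $J=H$, then $H$ is abelian and is inverted by all of $Hb$. If $|J|>3|H|/4$, then $J$ generates $H$, so $b$ normalises $H$, and $J=H$ by Lemma~\ref{roots}(1). If $H$ is abelian, then $J$ is a subgroup of $H$. These three observations prove~(2).
\end{proof}

\subsection{Counting lemmas}

A group of order $n$ is generated by at most $\log n$ elements. Consequently it has at most $2^{(\log n)^2}$ subgroups and at most that many automorphisms. The following lemma plays the same role for arbitrary overgroups of $R$.

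\begin{lemma}\label{sample}
Let $R$ be a group of order $n\geq2$. As $G$ ranges over the groups with $R\leq G\leq\Sym(R)$, at most $2^{O(\sqrt n(\log n)^2)}$ different partitions of $R$ into suborbits arise.
\end{lemma}

\begin{proof}
Let $a=\lceil\sqrt n\,\rceil$. A \emph{sample} is a map $f\colon X\to R$, where $X\subseteq R$ and $1\leq|X|\leq 2a$. There are at most $n^{4a}$ samples. Given a partition $\Pi$ of $R$, form $\Pi*f$ by merging the part containing $uv^{-1}$ with the part containing $u^f(v^f)^{-1}$, for all $u,v\in X$. This operation makes no reference to $G$.

Let $\Sigma$ be the suborbit partition of some $G$. Suppose that $\Pi$ refines $\Sigma$ and has $k$ more parts than $\Sigma$. We claim that, for some sample $f$, the partition $\Pi*f$ refines $\Sigma$ and has at most $7k/8$ more parts than $\Sigma$.

Within each suborbit, all but at most one of the parts of $\Pi$ occupy at most half of that suborbit. We may therefore select $k$ parts with this property. Fix a set $X_0\subseteq R$ of size $a$. Choose $v_1,\ldots,v_a\in R$ and $g\in G$ uniformly and independently, and let $f$ be the restriction of $g$ to $X_0\cup\{v_1,\ldots,v_a\}$. By Lemma~\ref{basic}(1), $\Pi*f$ refines $\Sigma$.

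Let $r$ lie in a selected part. The probability that $rv_i\in X_0$ for some $i$ is $1-(1-a/n)^a>1/2$. Condition on values of $v_1,\ldots,v_a$ for which this happens, and fix such an $i$. By Lemma~\ref{basic}(1), the element $(rv_i)^g(v_i^g)^{-1}$ is uniformly distributed in $\Orb(r)$, and so it lies outside the part of $r$ with probability at least $1/2$. Thus each selected part is merged with another part with probability at least $1/4$. For some outcome, at least $k/4$ parts are involved in mergers, and then the number of parts falls by at least $k/8$. The claim follows.

Start from the partition into singletons and apply the claim $t$ times, where $t=O(\log n)$ is the least integer with $n(7/8)^t<1$. The result is $\Sigma$. Hence $\Sigma$ is determined by a sequence of $t$ samples, and there are at most $n^{4at}$ such sequences.
\end{proof}

Call a partition \emph{admissible} if it is the suborbit partition of a group $G$ with $B<G\leq\Sym(R)$. The defect of $G$ depends only on this partition. Lemma~\ref{basic}(4) gives
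\begin{equation}\label{union}
\varepsilon(R)\leq\sum_{\Sigma\text{ admissible}}2^{-\delta(\Sigma)},
\end{equation}
and the sum has $2^{o(n)}$ terms by Lemma~\ref{sample}.

All our lower bounds come from one construction. For a central involution $z$ of $R$, put
\[
\omega_z(r)=\begin{cases}0&\text{if }r^2=z,\\ 1/2&\text{if }r^2=1,\\ 1/4&\text{otherwise.}\end{cases}
\]
For a subgroup $U$ of index $2$ containing $z$, let $d(U,z)=\sum_{r\notin U}\omega_z(r)$. Let $\phi_{U,z}$ be the automorphism of $R$ that fixes $U$ pointwise and multiplies every other element by $z$.

\begin{lemma}\label{twist}
Let $z$ be a central involution in a group $R$ of order $n$.
\begin{enumerate}
\item The proportion of inverse-closed sets preserved by $\phi_{U,z}$ is $2^{-d(U,z)}$. If $d(U,z)>0$, then $\varepsilon(R)\geq 2^{-d(U,z)}$.
\item At most $143$ subgroups $U$ satisfy $d(U,z)<n/24$.
\end{enumerate}
\end{lemma}

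\begin{proof}
For $r\notin U$, the colours $[r]$ and $[rz]$ coincide if $r^2=z$. Otherwise they are interchanged by $\phi_{U,z}$, and their union has two or four elements according as $r^2=1$ or not. So $d(U,z)$ counts the interchanged pairs of colours. If it is positive then $\phi_{U,z}\notin B$, and~(1) follows.

By Lemma~\ref{roots}(3), $\sum_{r\in R}\omega_z(r)=(n-\theta(z)+\theta(1))/4\geq n/8$. Let $\chi_U$ be the linear character with kernel $U$. If $d(U,z)<n/24$, then
\[
\langle\omega_z,\chi_U\rangle=\frac1n\Bigl(\sum_{r\in R}\omega_z(r)-2d(U,z)\Bigr)>\frac1{24}.
\]
The characters $\chi_U$ are orthonormal and $\langle\omega_z,\omega_z\rangle\leq1/4$. By Bessel's inequality, this happens for fewer than $24^2/4=144$ subgroups.
\end{proof}

For example, let $R=\D_4\times\C_4\times\C_2^\ell$. This group has non-central involutions, so $B=R$. Let $z$ be the involution of the factor $\C_4$ and let $U=\D_4\times\langle z\rangle\times\C_2^\ell$. Three quarters of the elements outside $U$ square to $z$, and none is an involution. Hence $d(U,z)=n/32$ and $\varepsilon(R)\geq2^{-n/32}$.

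\section{Cayley graphs on non-abelian groups other than $\Q_8\times\C_2^\ell$}\label{sec:general}

\begin{notation}\label{not2}
In addition to Notation~\ref{not1}, assume that $R$ is non-abelian, that $R\ncong\Q_8\times\C_2^\ell$, that $B<G$, and that $\delta(G)<n/24$.
\end{notation}

By Lemma~\ref{basic}(5), these assumptions imply that $0<|W|<n/6$. We show that they leave boundedly many possibilities for the suborbit partition.

\begin{lemma}\label{notelem}
Assume Notation~$\ref{not2}$. Then $H\nsubseteq I$.
\end{lemma}

\begin{proof}
Suppose that $H\subseteq I$, so that $\Orb(r)=[r]$ for every $r\in F$. We first show that
\begin{equation}\label{normalise}
a,b,ab\in F\quad\Longrightarrow\quad a^b\in[a].
\end{equation}
This is clear if $(ab)^{-1}\in[a]b^{-1}$, so assume otherwise. Choose $g\in G_1$ with $b^g=b^{-1}$. By Lemma~\ref{basic}(2), $(ab)^g\in[ab]\cap[a]b^{-1}$. Hence $ab\in[a]b^{-1}$, that is, $b^2\in\{1,a^{-2}\}$. Also $(ab)^{-1}\in\Orb(ab)\subseteq[a][b]$, so $b^{-1}a^{-1}$ equals $ab$ or $a^{-1}b$. In the first case $a^b=b^{-2}a^{-1}$. In the second, $a$ inverts $b$ and $a^b=ab^2$. Since $b^2\in\{1,a^{-2}\}$, both cases give $a^b\in[a]$.

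For fixed $a\in F$, the hypothesis of~\eqref{normalise} holds for more than $2n/3$ elements $b$. The elements normalising the set $[a]$ form a subgroup, so all of $R$ normalises $[a]$.

As $F$ generates $R$, it contains elements $a$ and $b$ that do not commute. Each inverts the other, and so $\langle a,b\rangle\cong\Q_8$. The centraliser $C$ of $\langle a,b\rangle$ in $R$ has index $4$, with cosets $C$, $aC$, $bC$ and $abC$. Let $u\in\{a,b,ab\}$ and $c\in C$. One of $a$ and $b$ conjugates $uc$ to $u^{-1}c\neq uc$. If $uc\in F$, it follows that $u^{-1}c=(uc)^{-1}$, so that $c^2=1$.

Since $R\ncong\Q_8\times\C_2^\ell$, the group $C$ is not an elementary abelian $2$-group. By Lemma~\ref{roots}(1), applied to the identity automorphism of $C$, at least $|C|/4$ of its elements satisfy $c^2\neq1$. Therefore $|W|\geq3|C|/4=3n/16>n/6$, a contradiction.
\end{proof}

\begin{lemma}\label{structure}
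Assume Notation~$\ref{not2}$. Then $\delta(G)\geq n/32$, and one of the following holds.
\begin{enumerate}
\item[(a)] $|R:H|=2$, and the suborbits are the orbits of $\phi_{H,z}$, where $z\in H$ is a central involution of $R$ with more than $n/3$ square roots.
\item[(b)] $|R:H|=4$, and $C=\cent RH$ is an abelian subgroup of index $2$ containing $H$. Every element of $R\setminus C$ lies in $F$ and inverts $H$. The group $H$ has exactly one non-identity square, and $W=\{hc\mid h\in H\setminus I\}$ for some $c\in F\cap(C\setminus H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=|R:H|$. Since $W\neq\emptyset$, we have $k\geq2$. In each case below we find that $|W|\geq n/8$, which gives $\delta(G)\geq n/32$.

\smallskip
\noindent\textbf{Case 1.} $k=2$.
\smallskip

Lemma~\ref{coset}(2) gives $|W|\geq n/8$. Since $|W|<n/6$, we have $|F\setminus H|>n/3$. Choose $b\in F\setminus H$ and put $z=b^2\in H\setminus\{1\}$. As $z^{-1}b=b^{-1}\in F$, Lemma~\ref{coset}(1) shows that $b$ inverts $z$. It also centralises $z$, so $z^2=1$. The same lemma now gives $\Orb(r)=\{r,rz\}$ for all $r\notin H$. From $\Orb(r^{-1})=\Orb(r)^{-1}$ we see that $z$ commutes with every $r\notin H$, and hence is central. Every element of $F\setminus H$ squares to $z$, so~(a) holds.

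\smallskip
\noindent\textbf{Case 2.} $k\geq3$.
\smallskip

If $H$ were non-abelian, Lemma~\ref{coset}(2) would give $|W|\geq(n-|H|)/4\geq n/6$. So $H$ is abelian, and its exponent is greater than $2$ by Lemma~\ref{notelem}. The elements of $R$ inverting $H$, if there are any, therefore form a coset of $C=\cent RH$ other than $C$. In particular, there are at most $n/2$ of them. By Lemma~\ref{coset}(2), at most $\lfloor k/2\rfloor$ of the $k-1$ right cosets other than $H$ lie in $F$, and
\[
\frac{|W|}n\geq\frac{\lceil k/2\rceil-1}{2k}.
\]
The right-hand side is at least $1/6$ unless $k=4$.

Thus $k=4$. Exactly two cosets other than $H$ lie in $F$, since otherwise $|W|\geq n/4$. It follows that $|R:C|=2$ and that these two cosets make up $R\setminus C$. As $|W|<n/6$, more than a third of the remaining coset $C\setminus H$ lies in $F$. Choose $c\in F\cap(C\setminus H)$. Then $C=\langle H,c\rangle$ is abelian, and $F\cap Hc=(H\cap I)c$ by Lemma~\ref{coset}(1). Hence the proper subgroup $H\cap I$ of $H$ has index less than $3$. This proves~(b), and shows that $|W|=n/8$.
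\end{proof}

\begin{lemma}\label{dicyclic}
Assume Notation~$\ref{not2}$ and case~{\rm(b)} of Lemma~$\ref{structure}$, and suppose that some $x\in R\setminus C$ inverts $C$. Put $y=x^2$. Then $C\cong\C_4^2\times\C_2^\ell$, and $y$ is a non-identity square in $C$. Moreover,
\[
H=\{a\in C\mid a^2\in\{1,t\}\},
\]
where $t$ is one of the other two non-identity squares in $C$, and $\Orb(r)=\{r,ry\}$ for all $r\notin H$.
\end{lemma}

\begin{proof}
Since $x\in F\setminus H$, we have $y\neq1$. As $x$ both inverts and centralises $y$, the element $y$ is a central involution. Every $r\in R\setminus C$ lies in $F\setminus H$ and squares to $y$, so $\Orb(r)=\{r,ry\}$. Now $c$ is a product of two such elements, and Lemma~\ref{basic}(2) yields $\{c,c^{-1}\}\subseteq\{c,cy\}$. Hence $c^2=y$, and $\Orb(r)=\{r,ry\}$ for $r\in Hc$ too.

Let $t$ be the non-identity square of $H$. The $n/8$ elements of $W$ square to $ty$. If $t=y$, then $W\subseteq I$ and $\delta(G)\geq n/16$, which is not the case. So the squares in $C$ form the four-group $\{1,t,y,ty\}$, with $1$ and $t$ arising from $H$ and the other two from $Hc$. The lemma follows.
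\end{proof}

\begin{theorem}\label{th:general}
Let $R$ be a non-abelian group of order $n$ with $R\ncong\Q_8\times\C_2^\ell$. Every admissible partition has defect at least $n/32$, and at most $298$ of them have defect less than $n/24$. Consequently,
\[
\varepsilon(R)\leq298\cdot2^{-n/32}+2^{-n/24+o(n)}.
\]
\end{theorem}

\begin{proof}
In view of~\eqref{union}, it suffices to count the partitions in Lemma~\ref{structure}. In case~(a) there are at most two choices for $z$, as $z$ has more than $n/3$ square roots. The defect equals $d(H,z)$, so Lemma~\ref{twist}(2) leaves at most $143$ choices for $H$. This gives at most $286$ partitions.

In case~(b) there are at most three choices for $C$. Indeed, every abelian subgroup of index $2$ contains $\Z R$, and if there are two such subgroups then $|R:\Z R|=4$. Fix $C$ and $x\in R\setminus C$. If $x$ inverts $C$, then Lemma~\ref{dicyclic} leaves two choices for $H$. Otherwise $H$ is the subgroup of all elements of $C$ inverted by $x$. Given $C$ and $H$, the suborbits outside $C\setminus H$ are determined, and those inside are the sets $\{r,rc^{-2}\}$. The elements of $C\setminus H$ have only two different squares, so there are two choices for $c^2$. This gives at most $12$ further partitions.
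\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:dic}$ when $R\ncong\Q_8\times\C_2^\ell$]
Suppose that $B<G$ and $\delta(G)<n/24$. Since $\iota\in G_1$, we have $H\leq A$. In case~(a) of Lemma~\ref{structure} we would get $H=A$ and $\Orb(r)=\{r,r^\iota\}=[r]$ for $r\notin A$, contrary to $W\neq\emptyset$. So~(b) holds, and $C=A$ because $A$ centralises $H$. By Lemma~\ref{dicyclic}, the pair $(A,y)$ is as in part~(1) of the theorem, and there are at most two possibilities for the suborbit partition. The upper bounds now follow from~\eqref{union}.

For the lower bounds, let $A_0$ be a subgroup of index $2$ in $A$ containing $y$, and put $U=A_0\cup A_0x$. Then $d(U,y)=\sum_{a\in A\setminus A_0}\omega_y(a)$. (The sets preserved by $\phi_{U,y}$ are among those estimated from above in Case~1 of the proof of~\cite[Theorem~3.5]{MSV}, where the exponent $1/32$ already occurs.)

In part~(1), take $A_0=\{a\in A\mid a^2\in\{1,t\}\}$ for a square $t\notin\{1,y\}$. Then $d(U,y)=n/32$, and whether an inverse-closed set is preserved by $\phi_{U,y}$ depends only on its intersection with $\{a\in A\mid a^2=ty\}$. The two choices of $t$ therefore give independent events, and $\varepsilon(R)\geq2\cdot2^{-n/32}-2^{-n/16}$.

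For $A=\C_{12}\times\C_2^\ell$ with $y$ a square, take $A_0=\C_6\times\C_2^\ell$. One third of the elements of $A\setminus A_0$ square to $y$, and none is an involution. So $d(U,y)=n/24$, and Lemma~\ref{twist}(1) applies.
\end{proof}

\section{Cayley graphs on abelian groups and on $\Q_8\times\C_2^\ell$}\label{sec:special}

\begin{theorem}\label{th:special}
Let $R$ be a group of order $n$ that is abelian or isomorphic to $\Q_8\times\C_2^\ell$. Every admissible partition has defect at least $n/16$. Consequently, $\varepsilon(R)\leq2^{-n/16+o(n)}$.
\end{theorem}

\begin{proof}
Assume Notation~\ref{not1}, with $B<G$. Here $I$ is a central subgroup of $R$. Also $B_1$ moves every element outside $I$, so $H\leq I$. (For $\Q_8\times\C_2^\ell$, use the maps $\iota$ attached to its three abelian subgroups of index $2$.) We apply Lemma~\ref{basic}(5).

\smallskip
\noindent\textbf{Case 1.} $|R:I|\leq4$.
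\smallskip

If $H<I$, then $I\setminus H\subseteq W$, so $|W\cap I|\geq n/8$ and $\delta(G)\geq n/16$. If $H=I$, then every element of $R$ inverts $H$. By Lemma~\ref{coset}(1), the non-empty set $W$ is then a union of cosets of $H$. Hence $|W|\geq n/4$, and again $\delta(G)\geq n/16$.

\smallskip
\noindent\textbf{Case 2.} $|R:I|\geq5$.
\smallskip

Now $R$ is abelian and no element has more than $n/5$ square roots. Choose $w\in W$ and $v\in\Orb(w)\setminus[w]$. At least $n-2|W|$ elements $b$ satisfy $b\in F$ and $wb^{-1}\in F$. For each of them, Lemma~\ref{basic}(2) gives
\[
v\in[wb^{-1}][b]=\{w,w^{-1},wb^{-2},w^{-1}b^2\},
\]
and so $b^2\in\{wv^{-1},wv\}$. Thus $n-2|W|\leq2n/5$, and $\delta(G)\geq|W|/4\geq3n/40>n/16$.

\smallskip
The bound on $\varepsilon(R)$ follows from~\eqref{union}.
\end{proof}

Theorem~\ref{th:main} is immediate from Theorems~\ref{th:general} and~\ref{th:special}. To finish the proofs of Theorems~\ref{th:dic} and~\ref{th:abelian}, we exhibit pairs with $d(U,z)=n/16$. For $R=\Q_8\times\C_2^\ell$ with $\ell\geq1$, take $U=\Q_8\times\C_2^{\ell-1}$ and let $z$ be the involution of $\Q_8$. Outside $U$ there are $n/8$ involutions, and all other elements square to $z$. For $R=\C_4\times\C_4\times\C_2^\ell$, let $z$ be the involution of the first factor and take $U=\langle z\rangle\times\C_4\times\C_2^\ell$. Half of the elements outside $U$ square to $z$, and none is an involution.

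\section{Sparse Cayley graphs}\label{sec:sparse}

Lemma~\ref{sample} is too weak for expected valencies below $\sqrt n$. Following Morris and Spiga~\cite{MS}, we instead count small overgroups by means of a theorem of Lubotzky. Large overgroups are handled by the next result, which is proved in Section~\ref{sec:large}.

\begin{theorem}\label{th:large}
There is an absolute constant $c_0$ with the following property. Assume Notation~$\ref{not1}$, with $n\geq2$. If $B$ is a maximal subgroup of $G$ and $\log|G|>c_0(\log n)^2$, then one of the following holds.
\begin{enumerate}
\item[(a)] There are subgroups $K$ and $U$ of $R$ such that
\begin{itemize}
\item $|U|\leq n/20$, and $K$ does not contain every square of $R$,
\item $|\Orb(r)\cap Kr|\geq2$ for every $r\in R\setminus U$, and
\item $Kr\subseteq\Orb(r)$ for at least half of the elements $r\in R$.
\end{itemize}
\item[(b)] Some non-identity element of $G$ fixes every vertex outside a set $Y$, where $|Y|\leq n/20$ and $Y$ is a union of at most $8(\log n)^2$ cosets of subgroups of $R$.
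\end{enumerate}
\end{theorem}

Lubotzky's theorem~\cite{Lubotzky} states that there are at most $N^{O(d\log N)}$ isomorphism classes of $d$-generated groups of order $N$. We also need a special case of Finner's inequality~\cite{Finner}. Suppose that each of the events $E_1,\ldots,E_j$ is determined by a subset of a family of independent random variables, and that each variable belongs to at most two of these subsets. Then $\Pr(\bigcap E_i)\leq\prod\Pr(E_i)^{1/2}$.

\begin{proof}[Proof of Theorem~$\ref{th:sparse}$]
Write $S=S_q$. Given $j\geq2$ colours, the probability that $S$ contains all or none of them is
\[
q^j+(1-q)^j\leq(q^2+(1-q)^2)^{j/2}\leq(1-q)^{j/2}.
\]
Hence, if the colours are partitioned into classes and $M$ colours lie in classes of size at least $2$, then
\begin{equation}\label{biased}
\Pr(S\text{ contains all or none of each class})\leq e^{-qM/2}.
\end{equation}

If $\Aut(\Cay(R,S))\neq B$, then this group has a subgroup $G$ in which $B$ is maximal, and $S$ is a union of suborbits of $G$. We bound the probability that such a $G$ exists in each of three cases.

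\smallskip
\noindent\textbf{Case 1.} $\log|G|\leq c_0(\log n)^2$.
\smallskip

The group $G$ is generated by at most $\log n+4$ elements. By Lubotzky's theorem there are $2^{O((\log n)^5)}$ choices for its isomorphism type. For each type there are $2^{O((\log n)^4)}$ choices for an embedding of $R$ and for the subgroup $G_1$. These data determine $G$ as a subgroup of $\Sym(R)$, because $r^g$ is the unique element of $R$ in $G_1rg$. By Theorems~\ref{th:general} and~\ref{th:special}, $\delta(G)\geq n/32$, so~\eqref{biased} applies to the cells of $G$ with $M\geq n/32$. This case has probability at most $2^{O((\log n)^5)}e^{-qn/64}$.

\smallskip
\noindent\textbf{Case 2.} $G$ satisfies Theorem~\ref{th:large}(a).
\smallskip

There are $2^{O((\log n)^2)}$ choices for $K$ and $U$, and we fix one.

Suppose that $q|K|>10$. At least half of the right cosets of $K$ are contained in $S$ or disjoint from $S$. There are at most $3^{n/|K|}\leq3^{qn/10}$ ways to specify which cosets are of each kind, and every specification prescribes $S$ on at least $n/4$ colours. The probability is thus at most $3^{qn/10}(1-q)^{n/4}\leq e^{-qn/8}$.

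Suppose instead that $q|K|\leq10$. Let $X=\{r\in R\setminus U\mid r^2\notin K\}$, so that $|X|\geq n/5$ by Lemma~\ref{roots}(4). For a right coset $\beta$ of $K$, let $E_\beta$ be the event that $S\cap\beta$ is not of the form $\{r\}$ with $r\in X$. The second property in Theorem~\ref{th:large}(a) forces every $E_\beta$ to occur. If $r\in X\cap\beta$, then $r^{-1}\notin\beta$, and so
\[
\Pr(S\cap\beta=\{r\})\geq q(1-q)^{|K|}\geq q\,4^{-q|K|}\geq4^{-10}q.
\]
Hence $\Pr(E_\beta)\leq\exp(-4^{-10}q|X\cap\beta|)$. Each colour meets at most two cosets, so Finner's inequality gives $\Pr(\bigcap E_\beta)\leq\exp(-4^{-10}qn/10)$.

\smallskip
\noindent\textbf{Case 3.} $G$ satisfies Theorem~\ref{th:large}(b).
\smallskip

The element provided by the theorem sends some vertex $u$ to a vertex $v\neq u$. There are $2^{O((\log n)^4)}$ choices for $Y$, $u$ and $v$, and we fix one. For $w\notin Y$, we have $wu^{-1}\in S$ if and only if $wv^{-1}\in S$. The colours of these two elements differ unless $(wu^{-1})^2=vu^{-1}$. By Lemma~\ref{roots}(2), they differ for at least $n/4-n/20=n/5$ vertices $w\notin Y$. So~\eqref{biased} applies with $M\geq n/10$, and the probability is at most $e^{-qn/20}$.

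\smallskip
The three cases together have probability at most
\[
2^{O((\log n)^5)}\exp(-4^{-10}qn/10).
\]
The theorem follows with $c_2=4^{-10}/20$, provided that $c_1$ is large enough.
\end{proof}

\section{Related results: isomorphism classes and digraphs}\label{sec:related}

The passage to unlabelled graphs is made as in~\cite[Section~5]{MSV}.

\begin{theorem}
Let $R$ be a group of order $n$. Among the isomorphism classes of Cayley graphs on $R$, the proportion having more than $|B|$ automorphisms is at most $2^{-n/32+O((\log n)^2)}$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be a Cayley graph on $R$ with $\Aut(\Gamma)=B$. If $\Cay(R,S)\cong\Gamma$, then some isomorphism $\varphi\colon\Cay(R,S)\to\Gamma$ fixes $1$. Since $r^\varphi=1^{\varphi^{-1}r\varphi}$, both $\varphi$ and $S$ are determined by the embedding $r\mapsto\varphi^{-1}r\varphi$ of $R$ in $B$. There are at most $(8n)^{\log n}$ such embeddings. The proportion in question is therefore at most $(8n)^{\log n}\varepsilon(R)/(1-\varepsilon(R))$, and Theorem~\ref{th:main} applies.
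\end{proof}

If $S$ is an arbitrary subset of $R$, then $\Cay(R,S)$ is a digraph. The following theorem replaces the bound $2^{-\Omega(n^{0.499}/(\log n)^3)}$ of~\cite{MS} by an optimal one.

\begin{theorem}
Let $R$ be a group of order $n$. The proportion of subsets $S$ of $R$ with $\Aut(\Cay(R,S))\neq R$ is at most $(1/2+o(1))n^22^{-n/4}$. Equality holds when $R\cong\C_2^\ell$.
\end{theorem}

\begin{proof}
Assume Notation~\ref{not1}, with $R<G$. If $|R:H|\geq3$, then $G$ has at most $(n+|H|)/2\leq2n/3$ suborbits. If $|R:H|=2$, then the suborbits outside $H$ have a common size by Lemma~\ref{basic}(3), and there are again at most $2n/3$ suborbits unless this size is $2$. In that event there are exactly $3n/4$ suborbits. They are determined by $H$ and by the suborbit of one chosen element outside $H$, which leaves at most $(n-1)(n/2-1)$ partitions. By Lemma~\ref{sample}, the proportion is at most
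\[
(n-1)(n/2-1)2^{-n/4}+2^{-n/3+o(n)}.
\]

For $R\cong\C_2^\ell$, the groups $\langle R,\phi_{U,z}\rangle$ give $(n-1)(n/2-1)$ distinct partitions with $3n/4$ parts. Any two of these groups generate a group with fewer than $3n/4$ suborbits, and hence with at most $2n/3$. By inclusion--exclusion, the proportion is at least $(n-1)(n/2-1)2^{-n/4}-n^42^{-n/3}$.
\end{proof}

\section{Proof of Theorem~\ref{th:large}}\label{sec:large}

We use two published results. The first depends on the classification of finite simple groups.
\begin{enumerate}
\item[(F1)] If a non-abelian simple group $T$ is not alternating and has a proper subgroup of index $\mu$, then $\log|T|=O((\log\mu)^2)$. This follows from~\cite[Theorem~1.1]{Maroti}.
\item[(F2)] Let $m\geq10$ and $1\leq j\leq m/4$. A subgroup of index less than $\binom mj$ in $\Alt(m)$ lies between the pointwise and the setwise stabiliser of some set of fewer than $j$ points. This follows from~\cite[Theorem~5.2A]{DM}.
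\end{enumerate}
The set in~(F2) is unique, being the complement of the largest orbit of the subgroup.

The next lemma is proved by the familiar supermodularity argument that produces Harder--Narasimhan filtrations. We write $\EE_v$ for the average over all points $v$.

\begin{lemma}\label{supermodular}
Let $G$ be a transitive group of degree $n$ with an abelian normal subgroup $P$. Suppose that $Z<P$ contains every normal subgroup of $G$ properly contained in $P$. Then, for every point $u$,
\[
\EE_v\log|P:P_uP_v|\leq\frac{(\log n)^2}{\log|P:Z|}.
\]
\end{lemma}

\begin{proof}
Put $\eta=\log n/\log|P:Z|$ and, for $X\leq P$, define
\[
\Phi(X)=\EE_v\log|P:XP_v|-\eta\log|P:X|.
\]
Any subgroups $X,Y\leq P$ satisfy $|P:X\cap Y|\,|P:XY|=|P:X|\,|P:Y|$ and $(X\cap Y)P_v\leq XP_v\cap YP_v$. It follows that
\[
\Phi(X\cap Y)+\Phi(XY)\geq\Phi(X)+\Phi(Y).
\]
The subgroups maximising $\Phi$ are therefore closed under intersection. As $\Phi$ is invariant under conjugation by $G$, the smallest of them, say $X_0$, is normal in $G$. If $X_0=P$, then $\Phi(X_0)=0$. Otherwise $X_0\leq Z$, and $\Phi(X_0)\leq\log n-\eta\log|P:Z|=0$. In either case $\Phi(P_u)\leq0$, and the lemma follows because $|P:P_u|\leq n$.
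\end{proof}

\begin{lemma}\label{equivariant}
Let $R\leq G\leq\Sym(R)$ with $|R|=n$, and let $G$ act transitively on a set $\Lambda$. Suppose that each vertex $v$ is assigned a set $\Delta(v)\subseteq\Lambda$ in such a way that $\Delta(v^g)=\Delta(v)^g$ for all $g\in G$. Then, for $\lambda\in\Lambda$, the set $Y_\lambda=\{v\mid\lambda\in\Delta(v)\}$ has size $n|\Delta(1)|/|\Lambda|$ and is a union of at most $|\Delta(1)|$ cosets of a subgroup of $R$.
\end{lemma}

\begin{proof}
The size is obtained by double counting. Moreover, $Y_\lambda$ is the union over $\kappa\in\Delta(1)$ of the sets $\{r\in R\mid\kappa^r=\lambda\}$. Each of these is empty or a coset of the stabiliser of $\lambda$ in $R$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:large}$]
The implied constants below do not depend on $c_0$, which we take to be sufficiently large. Let $N$ be the core of $B$ in $G$. Since $|N|\leq|B|\leq8n$, we have $|G:\cent GN|\leq|\Aut(N)|\leq2^{O((\log n)^2)}$, and so $\cent GN\nleq B$. Choose a normal subgroup $P$ of $G$ that is minimal subject to $P\leq\cent GN$ and $P\nleq B$. Put $Z=P\cap N$. Then $G=PB$ and $Z\leq\Z P$, and
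\begin{equation}\label{minimal}
X\trianglelefteq G,\ X<P\quad\Longrightarrow\quad X\leq Z.
\end{equation}
In particular, $P/Z$ is a chief factor of $G$. Moreover,
\begin{equation}\label{big}
\log|P:Z|\geq\log|G:B|\geq\tfrac12c_0(\log n)^2.
\end{equation}
The $P$-orbits are blocks for $G$. Hence the $P$-orbit $K$ of the vertex $1$ is a non-trivial subgroup of $R$, and the $P$-orbits are its right cosets.

\smallskip
\noindent\textbf{Case 1.} $P/Z$ is abelian.
\smallskip

We first show that $P$ is abelian. As $|B_1|\leq8$, there is a set of at most four vertices whose pointwise stabiliser in $B$ is trivial. Let $D$ be the pointwise stabiliser of this set in $P$. Then $D'\leq D\cap Z=1$ and $|P:D|\leq n^4$. So $P$ is generated by the abelian group $D$ and at most $4\log n$ further elements. Each of these has at most $|P'|\leq8n$ conjugates in $P$, and the elements of $D$ that commute with all of them are central in $P$. Hence $|P:\Z P|\leq2^{O((\log n)^2)}$. By~\eqref{big} we have $\Z P\nleq Z$, and so $\Z P=P$ by~\eqref{minimal}. Applying~\eqref{minimal} to the Sylow subgroups of $P$, we see that $P$ is a $p$-group for some prime $p$. Then $|K|$ is a power of $p$, and $p\leq n$.

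By Lemma~\ref{supermodular} and~\eqref{big}, $\EE_r\log|P:P_1P_r|\leq1/20$. So $P=P_rP_1$ for all but at most $n/20$ vertices $r$. For these vertices, $P_1$ is transitive on $Kr$. In particular, $Kr\subseteq\Orb(r)$ and $P_1$ moves $r$. The set $U$ of fixed points of $P_1$ is the subgroup $\norm R{P_1}$, and we have just shown that $|U|\leq n/20$. For $r\notin U$, the $P_1$-orbit of $r$ supplies at least two elements of $\Orb(r)\cap Kr$.

It remains to show that $K$ does not contain every square. Suppose that it does, so that $K\trianglelefteq R$ and $R/K$ is an elementary abelian $2$-group. Since $G=PB$, the quotient $V=P/Z$ is an irreducible $\mathbb F_pB$-module. Let $V_0$ be an irreducible $\mathbb F_pR$-submodule of $V$. The normal $p$-subgroup $K$ of $R$ acts trivially on $V_0$, and therefore $\dim V_0=1$. The images of $V_0$ under $B$ span $V$, and there are at most $|B:R|\leq8$ of them. Thus $|V|\leq n^8$, contrary to~\eqref{big}. This proves~(a).

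\smallskip
\noindent\textbf{Case 2.} $P/Z\cong T^k$ for a non-abelian simple group $T$.
\smallskip

By~\eqref{minimal}, $P$ is perfect. It is therefore a central product of $k$ quasisimple groups, its \emph{components}, which are permuted transitively by $G$. Let $\mu$ be the least index of a proper subgroup of $T$. Every proper subgroup of a component has a proper image in $T$, and so has index at least $\mu$. Let $t$ be the number of components that move the vertex $1$. We claim that
\begin{equation}\label{few}
\mu\leq n\qquad\text{and}\qquad\mu^t\leq n^2.
\end{equation}

Let $L^{(1)},\ldots,L^{(s)}$ be a minimal collection of components whose product is transitive on $K$, and let $M^{(i)}=P_1L^{(1)}\cdots L^{(i)}$. By minimality, $L^{(i)}\nleq M^{(i-1)}$. Hence $L^{(i)}$ moves $1$ and $|M^{(i)}:M^{(i-1)}|\geq\mu$. This gives $\mu^s\leq n$, with $s\geq1$. The product of the other $t-s$ components that move $1$ centralises a group transitive on $K$, so it induces a semiregular group on $K$. The kernel of this action contains none of these components, and is therefore central. Thus $\mu^{t-s}\leq|T|^{t-s}\leq n$, and~\eqref{few} follows. Since $\mu\geq5$, we also get $t\leq\log n$.

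Suppose that $k\geq20t$. Apply Lemma~\ref{equivariant} with $\Lambda$ the set of components and $\Delta(v)$ the set of those that move $v$. The vertices moved by a given component then form a set of size at most $n/20$ which is a union of at most $t$ cosets. So~(b) holds.

We may now assume that $k<20t\leq40\log n/\log\mu$. By~\eqref{big},
\[
\log|T|\geq\frac{c_0}{80}\log n\log\mu.
\]
As $\mu\leq n$, it follows from~(F1) that $T\cong\Alt(m)$ for some $m$. Then $\mu=m$ and $\log|T|\leq m\log m$, so $m\geq(c_0/80)\log n$. Put $j=\lfloor\log n\rfloor+1$. We may assume that $m\geq80j$, and then $\binom mj\geq2^j>n$.

For a component $L$, let $\Lambda_L$ be the natural $m$-element set of $L/\Z L$, identified with the set of subgroups of index $m$ in $L/\Z L$. The group $G$ acts transitively by conjugation on the disjoint union $\Lambda$ of the sets $\Lambda_L$. For each vertex $v$, the image of $L_v$ in $\Alt(\Lambda_L)$ has index at most $n$. Let $\Delta_L(v)\subseteq\Lambda_L$ be the set attached to this image by~(F2), and let $\Delta(v)=\bigcup_L\Delta_L(v)$. By the uniqueness in~(F2), Lemma~\ref{equivariant} applies. Since $\Delta_L(v)$ is empty when $L$ fixes $v$, we have $|\Delta(1)|\leq tj\leq2(\log n)^2$. Also $|Y_\lambda|\leq ntj/(km)\leq n/80$ for every $\lambda\in\Lambda$.

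Fix a component $L$ and four points of $\Lambda_L$, and let $Y$ be the union of the four corresponding sets $Y_\lambda$. Then $|Y|\leq n/20$, and $Y$ is a union of at most $8(\log n)^2$ cosets. Choose $g,h\in L$ that induce non-commuting $3$-cycles supported on these four points. If $v\notin Y$, then both $3$-cycles fix $\Delta_L(v)$ pointwise, and so they lie in the image of $L_v$. Thus $gz$ and $hz'$ fix $v$ for some $z,z'\in\Z L$. The non-identity element $[g,h]=[gz,hz']$ therefore fixes every vertex outside $Y$, and~(b) holds.
\end{proof}

\end{document}
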